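# Quasilimiting behavior for one-dimensional random walks and Lévy processes with arbitrary jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** An aperiodic random walk or Lévy process on the line is killed when it becomes negative, and is conditioned on long survival. Convergence of the conditioned law has been known only under regularity hypotheses on an exponential tilt of the increments. We show that no such hypothesis is needed. A strong ratio limit theorem always holds, with an explicit limit. The Yaglom limit exists if and only if the limiting density is integrable, which happens exactly when $\mathbb E e^{sX_1}<1$ for some $s>0$. Otherwise the conditioned process escapes to infinity. Ratios of survival probabilities converge in both cases. As an application we obtain the survival asymptotics, and the same dichotomy, for Poisson and geometric branching processes in an aperiodic i.i.d. environment with arbitrary tails.

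*AMS subject classifications.* Primary 60G50, 60G51; secondary 60F05, 60J80, 60K37.

*Key words and phrases.* Yaglom limit, strong ratio limit theorem, ballot theorem, branching process in random environment.

## 1. Introduction

### 1.1. Background and history

Let $X$ be a real random walk or Lévy process started at $0$, and put $I_t=\inf_{s\le t}X_s$. We start the process at $x\ge0$ and kill it on entering $(-\infty,0)$. The problem considered here is to decide, for every law of the increments, whether the distributions
$$\mu_t^x(\cdot):=\mathbb P(x+X_t\in\cdot\mid I_t\ge -x) \tag{1.1}$$
converge as $t\to\infty$. A limit that is a probability measure is called a *Yaglom limit*. For a queue it describes the workload during a long busy period, and for an insurer it describes the capital after a long spell without ruin.

The classical case was settled by Iglehart (1974). There the drift is negative, and the Laplace transform of $X_1$ attains its minimum inside the interval on which it is finite. An exponential tilt then produces a centered walk with light tails, and the local central limit theorem applies.

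When the minimum lies at an endpoint of that interval, the tilted walk may have almost any heavy right tail. Progress in this case has come one class of tails at a time. Doney (1989), Bertoin and Doney (1996) and Kyprianou and Palmowski (2006) assume attraction to a stable law or regular variation. Denisov and Shneer (2013) obtain the survival probability under a subexponentiality hypothesis on $\mathbb P(X_t\ge0)/t$, and verify it for further regular tails. By contrast, the *existence* of a quasistationary distribution is a matter of exponential moments alone [Ferrari et al. (1995), Groisman and Jonckheere (2018)]. To our knowledge it has remained open whether the same is true of convergence.

There is reason for doubt. The general convergence theorem of Kesten (1995) for chains on a half-line requires bounded jumps. Ratio limits can fail for processes that behave differently on different scales [Kozma (2014); see also Li (2026)], and a walk with a lacunary jump distribution does behave differently on different scales.

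For diffusions on a half-line, Kolb and Steinsaltz (2012) dispensed with regularity of the drift at infinity by dividing the problem in two. They first prove a ratio limit theorem on compact sets, using a Harnack inequality, compactness, and the concentration of the spectral measure at its base. This step never requires the asymptotics of the transition kernel itself. They then show, away from a borderline killing rate, that integrability of the limiting eigenfunction decides between convergence and escape. We prove analogous results for processes with independent increments. These have arbitrary jumps and are not reversible, so the spectral argument does not apply.

### 1.2. Heuristics

Tilt the process at the minimum of its Laplace transform. The probability $c(t)$ of being near the origin at time $t$ then decays more slowly than any exponential. This plays the part of moving the base of the spectrum to zero. The function $c$ can be extremely irregular, and we make no attempt to compute it.

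By the Wiener–Hopf factorization, the probability $k(t)$ of surviving and being near the origin satisfies an equation of the form
$$t\,k(t)=\int_0^t k(r)\,c(t-r)\,dr .$$
If bounded values of $r$ dominate the integral, then $k(t)$ is asymptotic to a multiple of $c(t)/t$. The regularity assumptions in earlier work serve to guarantee this domination.

Our observation is that it holds automatically. The ratio $c(r)c(t-r)/c(t)$ is essentially the probability that a bridge of length $t$ is near the origin at time $r$. The increments of a bridge are exchangeable. Conditioning on an event of subexponential probability cannot prevent a positive fraction of them from having each sign. Shuffling the increments therefore spreads out the position at time $r$, and gives
$$c(r)\,c(t-r)\le C\,c(t)\,r^{-1/2},\qquad 1\le r\le t/2 .$$
Together with the factor $1/r$ in $k(r)$, this leaves the integrable bound $r^{-3/2}$.

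### 1.3. Main results

We assume only that $X$ can move in both directions and is aperiodic; see Section 2.1. Let $\theta$ be the point at which $s\mapsto\mathbb Ee^{sX_1}$ is smallest. Let $V$ and $\widehat V$ be the renewal functions of the descending and ascending ladder heights of the process tilted by $\theta$.

(i) *Convergence on compacta.* The killed kernel from $x$ to $y$ is always asymptotic to $V(x)\widehat V(y)/t$ times the free kernel. This is Theorem 3.7. On the integers it is a ballot theorem for arbitrary step distributions, Corollary 3.8.

(ii) *Dichotomy.* If $\theta>0$, then $\mu_t^x$ converges to the quasistationary distribution with density proportional to $e^{-\theta y}\widehat V(y)$. If $\theta\le0$, this function is not integrable and the process escapes to infinity. This is Theorem 4.1.

(iii) *Survival probabilities.* The ratio of the survival probabilities from two starting points converges, whether or not there is a Yaglom limit. This is Theorem 4.3.

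(iv) *Branching processes in random environment.* For Poisson or geometric offspring, with the increments of $X$ as logarithmic means, the probability of surviving $n$ generations is asymptotic to a multiple of $\mathbb Ee^{I_n}$. The conditioned population size converges in law if $\theta>0$, and tends to infinity otherwise. This is Theorem 5.1.

These statements compare with earlier ones as follows.

- Asymptotics of type (i) were known for regular classes of processes, chiefly those attracted to a stable law [Alili and Doney (1999), Vatutin and Wachtel (2009), Doney (2012), Doney and Rivero (2013)]. There they hold uniformly in growing ranges of $x$ and $y$. We keep $x$ and $y$ bounded, and assume nothing about moments or tails.
- Item (ii) removes the regularity hypotheses described in Section 1.1. Its criterion is necessary and sufficient.
- For oscillating walks, (iii) goes back to Bertoin and Doney (1994). For walks drifting to $-\infty$, they and Denisov and Shneer (2013) need further hypotheses on the tail.
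- Results of type (iv) have been proved separately in each regime, assuming finite variance, Spitzer's condition, attraction to a stable law or regular variation [Geiger, Kersting and Vatutin (2003), Afanasyev et al. (2005, 2012, 2014), Vatutin and Zheng (2012), Bansaye and Vatutin (2017)]. Those papers allow more general offspring laws. The novelty here is the generality of the environment.

## 2. Assumptions, definitions and previous results

### 2.1. Terminology

The time set $\mathbb T$ is $\{0,1,2,\dots\}$ or $[0,\infty)$. The process $X$ has stationary independent increments and càdlàg paths, and $X_0=0$. In discrete time $dr$ denotes counting measure, and $\int_0^t$ means $\sum_{r=0}^{t-1}$. We assume throughout:

**(A1)** $\mathbb P(X_1>0)>0$ and $\mathbb P(X_1<0)>0$.

**(A2)** $X$ takes values in $\mathbb G$, where $\mathbb G=\mathbb Z$ or $\mathbb G=\mathbb R$. The differences of points in the support of $X_1$ generate a dense subgroup of $\mathbb G$.

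Condition (A1) says that the paths are not monotone, so it holds for every $X_s$ with $s>0$. Up to scaling, (A2) excludes only processes confined to a moving lattice $bt+\mathbb Z$. For those the law of $X_t$ modulo $1$ does not converge, so there can be no Yaglom limit.

Let $m$ be counting or Lebesgue measure on $\mathbb G$, and let $\mathbb G_+=\mathbb G\cap[0,\infty)$. Requirements of continuity on functions on $\mathbb G$ are void when $\mathbb G=\mathbb Z$. A *starting point* is a point $x\in\mathbb G_+$, with $x>0$ if time is continuous. We write
$$q_t(x)=\mathbb P(I_t\ge-x).$$
The letter $C$ denotes constants that do not depend on time.

The function $\varphi(s)=\mathbb Ee^{sX_1}\in(0,\infty]$ is lower semicontinuous and strictly convex where finite. By (A1) it tends to $\infty$ as $|s|\to\infty$. It therefore has a unique minimizer $\theta$, which is $0$ if there are no exponential moments. Put $\rho=\varphi(\theta)$. By convexity, $\theta>0$ if and only if $\varphi(s)<1$ for some $s>0$.

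The tilted law $\widetilde{\mathbb P}$ has density $\rho^{-t}e^{\theta X_t}$ on paths up to time $t$. Under $\widetilde{\mathbb P}$ the process again satisfies (A1) and (A2), and its minimizer is $0$. A tilde marks quantities computed under $\widetilde{\mathbb P}$. Our normalizing functions are
$$c(t)=\frac{\widetilde{\mathbb E}e^{-|X_t|}}{\int e^{-|z|}\,m(dz)},\qquad \ell(t)=\rho^tc(t). \tag{2.1}$$

### 2.2. Fluctuation identities

Write $z^{\pm}=\max(\pm z,0)$. Let $\Lambda_t$ be the law of $(-I_t,\,X_t-I_t)$, and let $M_t$ be the law of $(X_t^-,X_t^+)$. For $\alpha,\beta\ge0$ their Laplace transforms are
$$k_{\alpha,\beta}(t)=\mathbb E e^{\alpha I_t-\beta(X_t-I_t)},\qquad a_{\alpha,\beta}(t)=\mathbb Ee^{-\alpha X_t^--\beta X_t^+}.$$
In discrete time we also allow $\alpha=\infty$, so that $k_{\infty,0}(t)=q_t(0)$ and $a_{\infty,0}(t)=\mathbb P(X_t\ge0)$.

We use the Wiener–Hopf factorization in the following form: for $p>0$,
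$$\frac{\int_0^\infty e^{-pt}k_{\alpha,\beta}(t)\,dt}{\int_0^\infty e^{-pt}\,dt}
=\exp\Big\{\int_{t>0}e^{-pt}\,\frac{a_{\alpha,\beta}(t)-1}{t}\,dt\Big\}. \tag{2.2}$$
This is due to Spitzer (1956) in discrete time, and to Pecherskii and Rogozin (1969) in continuous time; see Sato (1999), Section 45.

**Lemma 2.1.** *For $t>0$,*
$$t\,k_{\alpha,\beta}(t)=\int_0^tk_{\alpha,\beta}(r)\,a_{\alpha,\beta}(t-r)\,dr,\qquad t\Lambda_t=\int_0^t\Lambda_r*M_{t-r}\,dr. \tag{2.3}$$
*For $p>0$, the measure $\int_0^\infty e^{-pt}\Lambda_t\,dt$ is a product measure.*

*Proof.* The logarithmic derivative of (2.2) in $p$ shows that the two sides of the first identity have the same Laplace transform in $t$. In continuous time both sides are continuous, so they agree everywhere. The second identity follows by uniqueness of Laplace transforms in $(\alpha,\beta)$. Finally, (2.2) factorizes because $a_{\alpha,\beta}-1=(a_{\alpha,0}-1)+(a_{0,\beta}-1)$. ∎

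Put $G=\int_0^\infty\widetilde\Lambda_r\,dr$. Corollary 3.6 will show that $G$ is locally finite. As an increasing limit of product measures it is then a product, and we write
$$G([0,x]\times[0,y])=V(x)\widehat V(y). \tag{2.4}$$
Up to constant factors, $V$ and $\widehat V$ are the ladder height renewal functions of the tilted process, but (2.4) will serve as their definition. They are nondecreasing. By right-continuity of paths they are positive on $(0,\infty)$, and in discrete time they are also positive at $0$. We set
$$h(x)=e^{\theta x}V(x),\qquad \widehat h(y)=e^{-\theta y}\widehat V(y).$$

### 2.3. Quasi-limiting and quasi-stationary behavior

For an initial distribution $\nu$, let $\mu_t^\nu$ be the law of the position at time $t$ given survival up to $t$. We use the terminology of Kolb and Steinsaltz (2012).

- There is *convergence on compacta* if, for each $z>0$, the measure $\mu_t^\nu(\cdot\mid[0,z])$ converges weakly to the normalized restriction of $\widehat h\,dm$ to $[0,z]$.
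- The process *escapes to infinity* if $\mu_t^\nu([0,z])\to0$ for every $z$.
- A probability measure $\pi$ is *quasistationary* if $\mu_t^\pi=\pi$ for all $t$.

### 2.4. Previous results

Besides (2.2), we rely on three classical facts.

(a) *Cramér's lower bound* holds for every real random walk [Dembo and Zeitouni (1998), Theorem 2.2.3]. In particular, if $\inf\varphi=1$, then $\mathbb P(|X_n|<\delta n)=e^{-o(n)}$ for each $\delta>0$.

(b) *The Littlewood–Offord inequality* [Erdős (1945)]. If $d_1,\dots,d_J\ge\delta$ and the signs are independent and fair, then $\sum\pm d_i$ falls in any given open interval of length $2\delta$ with probability at most $J^{-1/2}$.

(c) *The extended continuity theorem* [Feller (1971), Section XIII.1]. If the Laplace transforms of measures on $[0,\infty)$ converge on $(0,\infty)$ to the finite Laplace transform of a measure, then the distribution functions converge at all continuity points of the limit.

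Two further ingredients are borrowed, though we include proofs. The ratio limit theorem for the unkilled walk, Lemma 3.2, is due to Stone (1966). The method of reading asymptotics off (2.2), once the coefficients in the exponent are known to be subexponential, comes from Chover, Ney and Wainger (1973) and Iglehart (1974). The new estimate is Proposition 3.4, which shows that this method always applies.

## 3. Analytic results

In Sections 3.1–3.3 we assume $\theta=0$, so that $\widetilde{\mathbb P}=\mathbb P$. Section 3.1 treats the unkilled process. Section 3.2 contains the estimate on bridges, and Section 3.3 applies it to convolution equations. Section 3.4 undoes the tilt and proves the ratio limit theorem.

Let $\mathcal B$ be the family of functions $a_{\alpha,\beta}$ with $0<\alpha<\infty$ and $0\le\beta<\infty$, together with $a_{\infty,0}$ if time is discrete. Each member of $\mathcal B$ is bounded away from zero on bounded time intervals. Note that $c$ is a multiple of $a_{1,1}$.

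### 3.1. Entropy and a Harnack inequality

The next bound, which comes from Csiszár (1984), plays a role similar to that of spectral concentration.

**Lemma 3.1.** *Let $F:\mathbb R\to[0,1]$ be measurable, with $b=\mathbb EF(X_t)>0$. For $0<s\le t$,*
$$\int\Big|\frac{\mathbb EF(X_{t-s}+w)}{b}-1\Big|\,\mathbb P(X_s\in dw)\le\Big(\frac{2\log(1/b)}{\lfloor t/s\rfloor}\Big)^{1/2}.$$

*Proof.* The probability $\mathbb Q=b^{-1}F(X_t)\,\mathbb P$ has entropy at most $\log(1/b)$ relative to $\mathbb P$. Consider the first $n=\lfloor t/s\rfloor$ increments over intervals of length $s$. They are independent under $\mathbb P$. Under $\mathbb Q$ each has density $b^{-1}\mathbb EF(X_{t-s}+w)$ with respect to the law of $X_s$.

Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Each marginal therefore has relative entropy at most $n^{-1}\log(1/b)$. Now apply Pinsker's inequality. ∎

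**Lemma 3.2.** *Assume $\theta=0$.*

(i) *If $f$ is continuous $m$-almost everywhere and $|f(z)|\le Ce^{-\varepsilon|z|}$ for some $\varepsilon>0$, then $\mathbb Ef(X_t)/c(t)\to\int f\,dm$.*

(ii) *Every $b\in\mathcal B$ satisfies $b(t)=e^{-o(t)}$, and $b(t+s)\sim b(t)$ for each fixed $s$.*

(iii) *If $b=a_{\alpha,0}\in\mathcal B$, then $c(t)=o(b(t))$.*

*Proof.* Put $\psi_t(z)=\mathbb Ee^{-|X_t-z|}$. These functions satisfy the Harnack inequality
$$\psi_t(z')\le e^{|z-z'|}\psi_t(z). \tag{3.1}$$
Cramér's bound gives $\psi_n(0)=e^{-o(n)}$ along the integers. Since $\psi_{t+s}(0)\ge\psi_t(0)\psi_s(0)$, the same holds along $\mathbb T$.

Call a family of reals $(z_t)$ *slow* if $z_t=o(t)$. For such a family $\psi_t(z_t)=e^{-o(t)}$, by (3.1). Lemma 3.1 then gives
$$\psi_{t-s}(z_t-w)/\psi_t(z_t)\longrightarrow1 \tag{3.2}$$
in probability with respect to $\mathbb P(X_s\in dw)$. By (3.1), the convergence holds at every $w$ in the support of $X_s$.

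Let $D$ be the set of reals $d$ such that $\psi_t(z_t+d)\sim\psi_t(z_t)$ for all slow families. It is a group, and it is closed by (3.1). By (3.2) it contains all differences of points in the support of $X_1$. Hence $D\supset\mathbb G$. Taking $z_t=0$ in (3.2), and noting that $w\in\mathbb G$, we obtain $c(t-s)\sim c(t)$.

Fix $\varepsilon>0$. There is $\delta>0$ such that
$$|\log\psi_t(z+1)-\log\psi_t(z)|\le\varepsilon\qquad\text{for }t\ge1/\delta,\ |z|\le\delta t,$$
since otherwise we could build a slow family showing that $1\notin D$. Thus $\psi_t(j)\le e^{\varepsilon|j|}\psi_t(0)$ for integers $|j|\le\delta t$. For large $t$ the same bound holds when $|j|>\delta t$, because its right side then exceeds $1$. Therefore, for all large $t$,
$$\mathbb P(|X_t-j|\le1)\le e^{1+\varepsilon|j|}\,\psi_t(0),\qquad j\in\mathbb Z. \tag{3.3}$$

By (3.3) the measures $\mathbb P(X_t\in\cdot)/\psi_t(0)$ are vaguely relatively compact as $t\to\infty$, and exponentially decaying functions are uniformly integrable with respect to them. Any limit point $m'$ is carried by $\mathbb G$ and satisfies
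$$\int e^{-|y-z|}\,m'(dy)=1\qquad\text{for all }z\in\mathbb G .$$
If $\mathbb G=\mathbb R$, apply $1-d^2/dz^2$ in the sense of distributions. If $\mathbb G=\mathbb Z$, apply $g\mapsto(e+e^{-1})g(z)-g(z+1)-g(z-1)$. In either case the kernel becomes a multiple of a point mass. So $m'$ is a multiple of $m$, and the equation fixes the multiple. This proves (i), and also (ii) when $\beta>0$.

Now let $b=a_{\alpha,0}$. For every $L$ we have $b(t)\ge\mathbb P(0\le X_t\le L)\sim m([0,L])\,c(t)$. This proves (iii) and shows that $b(t)=e^{-o(t)}$.

Finally, $b(t)=\mathbb EF(X_t)$ with $F$ nondecreasing. By Lemma 3.1, $\mathbb EF(X_{t-s}+w)/b(t)\to1$ in probability. Both $\{w>0\}$ and $\{w<0\}$ have positive mass, so monotonicity gives convergence at $w=0$. That is, $b(t-s)\sim b(t)$. ∎

### 3.2. Bridges do not concentrate

Write $\langle r,t\rangle=1+\min(r,t-r)$.

**Lemma 3.3.** *There are $C,\eta>0$ such that, for all $0\le r\le t$ and all measurable $F:\mathbb R\to[0,1]$,*
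$$\mathbb E\big[e^{-|X_r|}F(X_t)\big]\le C\langle r,t\rangle^{-1/2}\,\mathbb EF(X_t)+Ce^{-\eta t}.$$

*Proof.* Put $n=\lfloor\min(r,t-r)\rfloor$. We may assume $n\ge2$. Cut each of $[0,r]$ and $[r,t]$ into unit intervals and a remainder shorter than $1$. This produces $N\ge t-2$ unit increments.

Choose $\delta,p>0$ such that $\mathbb P(X_1\ge\delta)$ and $\mathbb P(X_1\le-\delta)$ are both at least $2p$. Let $A$ be the event that at least $pN$ of the unit increments are $\ge\delta$ and at least $pN$ are $\le-\delta$. Hoeffding's inequality gives $\mathbb P(A^c)\le2e^{-2p^2N}$.

Pair $n$ of the unit intervals before time $r$ with $n$ of those after it. Rearrange the $N$ unit increments by an independent uniform permutation. Then swap the two entries of each pair independently with probability $1/2$. These operations leave $X_t$ and $A$ unchanged, and preserve the joint law of all the increments. Let $X_r'$ be the new position at time $r$. It suffices to show, for fixed increments in $A$, that the average of $e^{-|X_r'|}$ over the rearrangement is at most $Cn^{-1/2}$.

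Call a pair *mixed* if, after the permutation, one entry is $\ge\delta$ and the other is $\le-\delta$. Let $J$ be the number of mixed pairs. Each pair is mixed with probability at least $2p^2$. The indicators of two different pairs have covariance $O(1/N)$, because four draws with and without replacement are within $6/N$ in total variation. Thus $\operatorname{Var}J\le Cn$, and $J<p^2n$ with probability at most $C/n$.

Now fix the permutation and the swaps of the pairs that are not mixed. Then $X_r'$ is a constant plus a sum of $J$ terms $\pm d_i$, with $d_i\ge\delta$ and independent fair signs. Cover the line by intervals of length $\delta$ and apply the Littlewood–Offord inequality to each. The conditional mean of $e^{-|X_r'|}$ is at most $CJ^{-1/2}$, which completes the proof. ∎

**Proposition 3.4.** *Assume $\theta=0$ and let $b\in\mathcal B$. For all $0\le r\le t$,*
$$c(r)\,b(t-r)\le C\langle r,t\rangle^{-1/2}\,b(t). \tag{3.4}$$

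*Proof.* Suppose first that $b=a_{\alpha,\beta}$ with $\alpha<\infty$. Then $b(t)=\mathbb EF(X_t)$, where $\log F$ is Lipschitz with constant $\lambda=\max(\alpha,\beta)$. By Lemma 3.2(i), $c(r)\le C\,\mathbb Ee^{-(\lambda+1)|X_r|}$ for all $r$. Independence of the increments gives
$$c(r)b(t-r)\le C\,\mathbb E\big[e^{-(\lambda+1)|X_r|}F(X_t-X_r)\big]\le C\,\mathbb E\big[e^{-|X_r|}F(X_t)\big].$$
Apply Lemma 3.3. The term $e^{-\eta t}$ is at most $C(1+t)^{-1/2}b(t)$, by Lemma 3.2(ii).

For $a_{\infty,0}$, note that $0\le a_{1,0}-a_{\infty,0}\le a_{1,1}$. By Lemma 3.2(iii) the functions $a_{\infty,0}$ and $a_{1,0}$ are therefore comparable, and (3.4) carries over. ∎

### 3.3. Convolution equations

We consider locally finite measures on $\mathbb T$ of the form
$$W(dr)=w_0\,\delta_0(dr)+\mathbf 1_{\{r>0\}}w(r)\,dr .$$
We call $W$ *tame* if $r\,w(r)\le Cc(r)$ for all $r>0$. Its total mass is written $|W|$.

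**Lemma 3.5.** *Assume $\theta=0$.*

(i) *If $t\,w(t)\le C\int_{[0,t)}c(t-r)\,W(dr)$ for all $t>0$, then $W$ is tame.*

(ii) *If $W$ is tame and $b\in\mathcal B$, then $|W|<\infty$, and for $K\ge1$,*
$$\int_{[K,t)}b(t-r)\,W(dr)\le CK^{-1/2}b(t),\qquad \frac1{b(t)}\int_{[0,t)}b(t-r)\,W(dr)\to|W|. \tag{3.5}$$

*Proof.* Splitting the range at $t/2$ shows that
$$\int_{[K,t)}r^{-1}\langle r,t\rangle^{-1/2}\,dr\le CK^{-1/2}\qquad(1\le K<t). \tag{3.6}$$

For (i), let $R(T)=\sup_{0<t\le T}t\,w(t)/c(t)$, which is finite by the hypothesis. Apply (3.4) with $b=c$, separately for $r<K$ and $r\ge K$, and use (3.6) on the second range. We obtain
$$R(T)\le C_K+C K^{-1/2}R(T),$$
where $C$ depends on neither $K$ nor $T$, and $C_K$ does not depend on $T$. Choosing $K$ large bounds $R(T)$ uniformly.

The inequality in (3.5) follows from tameness, (3.4) and (3.6). By Lemma 3.2(ii), $b(t-r)/b(t)\to1$ for each $r$, so Fatou's lemma gives $|W|<\infty$. For $r<K$ this ratio is bounded, by (3.4). The limit in (3.5) follows by dominated convergence on $[0,K)$, letting $K\to\infty$ afterwards. ∎

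**Corollary 3.6.** *Assume $\theta=0$ and let $0<\alpha,\beta<\infty$. The measure $k_{\alpha,\beta}(r)\,dr$ is tame, and $t\,k_{\alpha,\beta}(t)/c(t)$ has a finite positive limit. In particular, $G$ has a finite Laplace transform at $(\alpha,\beta)$.*

*Proof.* By Lemma 3.2(i), $a_{\alpha,\beta}/c$ is bounded and has a positive limit. Apply Lemma 3.5 to (2.3). ∎

### 3.4. Strong ratio limit theorem

We now allow any value of $\theta$. Lemma 3.2, applied under $\widetilde{\mathbb P}$, gives
$$\frac{\ell(t+s)}{\ell(t)}\to\rho^s,\qquad \frac{\mathbb P(X_t\in dz)}{\ell(t)}\to e^{-\theta z}m(dz)\quad\text{vaguely}. \tag{3.7}$$

**Theorem 3.7.** *Let $f$ be a function on $\mathbb G_+$ that is continuous $m$-almost everywhere and satisfies $|f(y)|\le e^{(\theta-\varepsilon)y}$ for some $\varepsilon>0$. For every $x\in\mathbb G_+$,*
$$\lim_{t\to\infty}\frac t{\ell(t)}\,\mathbb E\big[f(x+X_t);\,I_t\ge-x\big]=h(x)\int_{\mathbb G_+}f\,\widehat h\,dm. \tag{3.8}$$
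*The expression under the limit is at most $C_\varepsilon e^{(\theta+2\varepsilon)x}$ in absolute value, uniformly in $t$, $x$ and $f$.*

*Proof.* The expectation equals $\rho^te^{\theta x}\,\widetilde{\mathbb E}[\tilde f(x+X_t);I_t\ge-x]$, where $\tilde f(y)=e^{-\theta y}f(y)$. So we may assume $\theta=0$.

For $u\ge0$, the inequality $u+z^-\le x$ is equivalent to the pair $u\le x$ and $z\ge u-x$. The second identity in (2.3) therefore gives
$$t\,\mathbb E[f(x+X_t);I_t\ge-x]=\int_0^t dr\int_{\{u\le x\}}\Lambda_r(du,dv)\,\mathbb E\big[f(x-u+v+X_{t-r});\,X_{t-r}\ge u-x\big]. \tag{3.9}$$

Fix $(r,u,v)$. By Lemma 3.2, the last expectation divided by $c(t)$ converges to $\int_{\{y\ge v\}}f(y)\,m(dy)$.

For domination, observe that whenever $u\le x$ and $z\ge u-x$,
$$|f(x-u+v+z)|\le e^{2\varepsilon x}e^{-\varepsilon(u+v+|z|)}.$$
The $dr$-integrand in (3.9) is thus at most $C_\varepsilon e^{2\varepsilon x}k_{\varepsilon,\varepsilon}(r)\,c(t-r)$ in absolute value. Corollary 3.6 and (3.5) now give the uniform bound. They also show that the range $r\ge K$ contributes $O(K^{-1/2}c(t))$.

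Using dominated convergence on $r<K$, and then letting $K\to\infty$, we find that (3.9) divided by $c(t)$ converges to
$$\int_{\{u\le x\}}G(du,dv)\int_{\{y\ge v\}}f(y)\,m(dy)=\int_{\mathbb G_+}f(y)\,G([0,x]\times[0,y])\,m(dy).$$
By (2.4) this is (3.8). ∎

Dividing (3.8) by (3.7) gives the following.

**Corollary 3.8.** *If $\mathbb G=\mathbb Z$, then for all integers $x,y\ge0$,*
$$\lim_{t\to\infty}t\;\mathbb P(I_t\ge-x\mid x+X_t=y)=V(x)\widehat V(y).$$

## 4. Convergence to quasistationarity

### 4.1. The dichotomy and the integrability of the limiting density

**Theorem 4.1.** *Let $\nu$ be a distribution on starting points with $\int e^{\kappa x}\nu(dx)<\infty$ for some $\kappa>\theta$. Then there is convergence on compacta, and the following are equivalent:*

(a) *$\mathbb Ee^{sX_1}<1$ for some $s>0$;*

(b) *$\int_{\mathbb G_+}\widehat h\,dm<\infty$;*

(c) *$\mu_t^\nu$ converges weakly to a probability measure.*

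*If they hold, the limit is $\pi=\widehat h\,dm\big/\int_{\mathbb G_+}\widehat h\,dm$. This measure is quasistationary, with survival probability $\rho^t$, and*
$$\int q_t\,d\nu\sim\frac{\ell(t)}t\int h\,d\nu\int_{\mathbb G_+}\widehat h\,dm. \tag{4.1}$$
*If they fail, the process escapes to infinity.*

*Proof.* In Theorem 3.7 we may decrease $\varepsilon$ until $\theta+2\varepsilon\le\kappa$. The uniform bound then allows us to integrate (3.8) against $\nu$, and $0<\int h\,d\nu<\infty$. Taking $f$ supported in $[0,z]$ gives convergence on compacta.

Suppose that (a) holds, so that $\theta>0$. Then (3.8) applies to every bounded $f$ that is continuous almost everywhere. The choice $f=1$ gives (b) and (4.1), and a quotient gives $\mu_t^\nu\to\pi$.

To see that $\pi$ is quasistationary, let $f$ be bounded and continuous, and put $P_sf(y)=\mathbb E[f(y+X_s);I_s\ge-y]$. This function is bounded, and is continuous except at the atoms of $-I_s$. Apply (3.8) to $P_sf$ at time $t$, and to $f$ at time $t+s$. The Markov property and (3.7) yield $\int P_sf\,d\pi=\rho^s\int f\,d\pi$.

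Suppose instead that $\theta\le0$. Then $\widehat h$ is nondecreasing and not identically zero, so (b) fails. For $0<z<z'$,
$$\limsup_{t\to\infty}\mu_t^\nu([0,z])\le\frac{\int_{[0,z]}\widehat h\,dm}{\int_{[0,z']}\widehat h\,dm}.$$
The right side tends to $0$ as $z'\to\infty$. Hence the process escapes, and (c) fails. ∎

As an example, let $X_1$ take the values $-1$ and $-2$ with equal probabilities, and the values $n_j=2^{2^j}$ with probabilities $\delta e^{-n_j}n_j^{-2}$. For small $\delta$ we have $\theta=1$. The tilted walk has negative drift and a lacunary right tail, which is neither regularly varying nor subexponential. The Yaglom limit exists all the same.

### 4.2. Survival probabilities

When $\theta=0$ the surviving mass leaves every compact set, so Theorem 3.7 does not control $q_t$. We apply Proposition 3.4 again, this time with a one-sided function $b$.

**Lemma 4.2.** *Assume $\theta=0$. Let $k=k_{\alpha,0}$ with $\alpha>0$, where $\alpha=\infty$ is allowed in discrete time. Then $k(t+s)\sim k(t)$ for each $s$, and for every tame $W$,*
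$$\frac1{k(t)}\int_{[0,t]}k(t-r)\,W(dr)\to|W|.$$

*Proof.* Put $b=a_{\alpha,0}$. We have $I_{t+s}\ge I_t+I'_s$, where $I'$ is the infimum of the process restarted at time $t$. So $k$ is positive and nonincreasing, and $k(t+s)\ge k(t)k(s)$.

Let $g$ be any bounded function with $g(t)/b(t)\to\gamma$. Given $\varepsilon>0$, choose $K$ such that $|g-\gamma b|\le\varepsilon b$ beyond $K$. By (2.3),
$$\Big|\int_0^tk(r)g(t-r)\,dr-\gamma\,t\,k(t)\Big|\le\varepsilon\,t\,k(t)+CK\,k(t-K).$$
The last term is at most $CKk(t)/k(K)$. Hence
$$\frac1{t\,k(t)}\int_0^tk(r)\,g(t-r)\,dr\to\gamma. \tag{4.2}$$

Take first $g=b(\cdot+s)$. By (2.3) and (4.2), $(t+s)k(t+s)\ge(1-o(1))\,t\,k(t)$. Since $k$ is nonincreasing, $k(t+s)\sim k(t)$.

Next write $t=r+(t-r)$, and apply (2.3) to $(t-r)k(t-r)$. This gives
$$t\int_{[0,t]}k(t-r)\,W(dr)=\int_0^tk(r)\,g(t-r)\,dr,\qquad g(s)=s\,w(s)+\int_{[0,s)}b(s-r)\,W(dr).$$
Here $s\,w(s)\le Cc(s)=o(b(s))$. So $g$ is bounded, and $g/b\to|W|$ by (3.5). Now use (4.2). ∎

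**Theorem 4.3.** *Let $x,y$ be starting points and let $s\in\mathbb T$. In the case where time is continuous, $\mathbb G=\mathbb R$ and $\theta=0$, assume that $x$ and $y$ are not among the countably many discontinuities of $V$. If $\theta\ge0$, then*
$$\lim_{t\to\infty}\frac{q_{t+s}(x)}{q_t(y)}=\rho^s\,\frac{h(x)}{h(y)}.$$
*If $\theta<0$, then $q_t(x)$ decreases to a positive limit, so the ratio again converges.*

*Proof.* For $\theta>0$ use (4.1) and (3.7). For $\theta<0$ the process $e^{\theta X_t}$ is a supermartingale, so $q_t(x)\ge1-e^{\theta x}$. The point $x=0$ in discrete time is handled by making one positive step.

Let $\theta=0$. Fix $0<\alpha<\alpha'$, allowing $\alpha'=\infty$ in discrete time. Put
$$d(t)=\frac{a_{\alpha,0}(t)-a_{\alpha',0}(t)}t\quad(t>0),\qquad w=\sum_{j\ge1}\frac{d^{*j}}{j!},\qquad W=\delta_0+w(r)\,dr .$$
The function $d$ is nonnegative. It is locally integrable because the exponent in (2.2) is finite. Also $t\,d(t)\le a_{\alpha,\alpha}(t)\le Cc(t)$.

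By symmetry of the convolution, $t\,d^{*j}(t)$ is $j$ times the convolution of $s\,d(s)$ with $d^{*(j-1)}$. Consequently
$$t\,w(t)=\int_{[0,t)}(t-r)\,d(t-r)\,W(dr),$$
and $W$ is tame by Lemma 3.5(i).

By (2.2), the Laplace transform of $k_{\alpha,0}$ is the product of those of $k_{\alpha',0}$ and $W$. Thus
$$k_{\alpha,0}(t)=\int_{[0,t]}k_{\alpha',0}(t-r)\,W(dr).$$
In continuous time this holds for every $t$, because both sides are continuous. Lemma 4.2 now gives
$$\lim_{t\to\infty}\frac{k_{\alpha,0}(t)}{k_{\alpha',0}(t)}=|W|=\frac{\int_{[0,\infty)} e^{-\alpha u}\,dV(u)}{\int_{[0,\infty)} e^{-\alpha'u}\,dV(u)}. \tag{4.3}$$
For the second equality, note that $|W|$ is the limit as $p\downarrow0$ of the ratio of the Laplace transforms of $k_{\alpha,0}$ and $k_{\alpha',0}$. By the product property in Lemma 2.1, we may replace these by $k_{\alpha,1}$ and $k_{\alpha',1}$. The limit is then read off from (2.4).

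Take one of the two parameters in (4.3) equal to $1$. The continuity theorem, applied to the measures $\mathbb P(-I_t\in du)/k_{1,0}(t)$, shows that $q_t(x)/k_{1,0}(t)$ converges to a fixed multiple of $V(x)$ at every continuity point of $V$. When $\mathbb G=\mathbb Z$ we apply this at $x+\frac12$. Together with Lemma 4.2, this proves the theorem in continuous time.

In discrete time we treat all $x\ge0$ directly. Put $w_0=1$ and
$$w(j)=\mathbb P(X_j\ge-x,\ X_j<X_i\text{ for all }i<j).$$
Since $w(j)\le e^xk_{1,1}(j)$, this defines a tame measure $W_x$. Decomposing at the first time the minimum is attained gives
$$\Lambda_n([0,x]\times B)=\sum_{j=0}^nW_x(\{j\})\,\Lambda_{n-j}(\{0\}\times B).$$
Summing over $n$ with $B=[0,1]$ shows that $|W_x|=V(x)/V(0)$. With $B=[0,\infty)$, Lemma 4.2 gives $q_n(x)/q_n(0)\to|W_x|$. ∎

## 5. Branching processes in random environment

In this section time is discrete. Given $X$, let $Z$ be a branching process with $Z_0=1$, in which each member of generation $j-1$ has mean number of offspring $\exp(X_j-X_{j-1})$. The offspring laws are either all Poisson or all geometric on $\{0,1,2,\dots\}$. We assume nothing about $X$ beyond (A1) and (A2).

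**Theorem 5.1.** *There is $\Gamma\in(0,\infty)$ such that*
$$\mathbb P(Z_n>0)\sim\Gamma\,\mathbb Ee^{I_n}.$$
*If $\theta>0$, the law of $Z_n$ given $Z_n>0$ converges to a probability distribution on $\{1,2,\dots\}$. If $\theta\le0$, then $\mathbb P(Z_n\le z\mid Z_n>0)\to0$ for every $z$.*

As in the papers cited in Section 1.3, the proof rests on locating the times at which the walk is close to its minimum. Write $k(n)=\mathbb Ee^{I_n}$, and put
$$\mathbb Q_n=\frac{e^{I_n}}{k(n)}\,\mathbb P,\qquad e_j=\exp(I_n-X_j)\in(0,1]\quad(0\le j\le n).$$

**Lemma 5.2.** *Under $\mathbb Q_n$, the following hold as $n\to\infty$.*

(i) *For each $K$, the vector $(e_0,\dots,e_K,e_{n-K},\dots,e_n)$ converges in law.*

(ii) *For each $\delta>0$, $\ \lim_{K\to\infty}\limsup_n\mathbb Q_n\big(\sum_{K<j<n-K}e_j>\delta\big)=0$.*

(iii) *The limit of $e_n$ is almost surely positive if $\theta>0$, and is zero if $\theta\le0$.*

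*Proof.* Suppose $\theta<0$. Then $\rho<1$, and the Borel–Cantelli lemma gives $\liminf X_n/n>0$ almost surely. So $I_n$ is eventually constant and $\sum_je^{-X_j}<\infty$. The measures $\mathbb Q_n$ converge in total variation to a law that is absolutely continuous with respect to $\mathbb P$. All three claims follow.

We next treat $0\le\theta<1$, in two steps. Given $j$, let $I'$ be the minimum of the walk restarted at time $j$ and run for $n-j$ steps. Thus $I_n=\min(I_j,X_j+I')$.

*Step 1: the middle of the path.* Let $\theta=0$. By (4.3), $k_{1/2,0}\le Ck$, so $I_n$ is tight under $\mathbb Q_n$. Since $2I_n\le\frac32I_j+\frac12(X_j+I')$,
$$\mathbb Q_n[e_j]\le k_{1,1/2}(j)\,\frac{k_{1/2,0}(n-j)}{k(n)}.$$
Corollary 3.6 and Lemma 4.2 give
$$\limsup_n\sum_{K<j\le n}\mathbb Q_n[e_j]\le C\sum_{j>K}k_{1,1/2}(j),$$
which tends to $0$ as $K\to\infty$. This proves (ii). It also shows that $e_{n-K},\dots,e_n$ tend to $0$ in probability, which proves (iii).

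Let $0<\theta<1$. Then $k(n)=\rho^n\tilde k_{1-\theta,\theta}(n)$, and by Corollary 3.6 this is asymptotic to a multiple of $\ell(n)/n$. The same corollary bounds $\tilde k_{1-\theta-\varepsilon,\theta-\varepsilon}/\tilde k_{1-\theta,\theta}$ for small $\varepsilon$. So $(I_n,X_n)$ is tight under $\mathbb Q_n$, and every limit law of $e_n$ is carried by $(0,1]$. Since $2I_n\le I_j+X_j+I'$, Proposition 3.4 gives
$$\sum_{K<j<n-K}\mathbb Q_n[e_j]\le\sum_{K<j<n-K}\frac{k(j)k(n-j)}{k(n)}\le C\sum_{K<j<n-K}\frac{n\,\langle j,n\rangle^{-1/2}}{j(n-j)}\le CK^{-1/2}.$$
This proves (ii).

*Step 2: the ends of the path.* Let $Y_n=(X_{n-K},\dots,X_n)$ if $\theta>0$, and omit $Y_n$ if $\theta=0$. We claim that $(X_1,\dots,X_K,Y_n)$ converges in law under $\mathbb Q_n$, where the first $K$ coordinates take values in $(-\infty,\infty]$.

The first $K$ coordinates are bounded below by $I_n$. The last $K$ increments have bounded density with respect to their law under $\mathbb P$, because $e^{I_n}\le e^{I_{n-K}}$ and $k(n-K)\le Ck(n)$. With Step 1, this gives tightness.

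Similarly, the first $i$ increments have density at most $Ce^{X_i}$. Hence in any limit law, if the $i$th coordinate is finite then so are all the earlier ones. Such a law is determined by the limits of
$$\mathbb Q_n[\Psi(X_1,\dots,X_i,Y_n)],\qquad 0\le i\le K, \tag{5.1}$$
for continuous $\Psi$ of compact support in Euclidean space. It remains to show that these limits exist.

Note that $e^{I_n}$ is a constant multiple of $\int_{\mathbb G_+}e^{-x}\mathbf 1_{\{I_n\ge-x\}}\,m(dx)$. It is therefore enough to prove that $\mathbb E[\Psi;I_n\ge-x]/k(n)$ converges for each $x$, and is bounded by $Ce^{\kappa x}$ for some $\kappa<1$.

If $\theta=0$, the numerator equals $\mathbb E[\Psi\,q_{n-i}(x+X_i);I_i\ge-x]$. Convergence follows from Theorem 4.3 and (4.3). The bound follows from $q_n(y)\le e^{y/2}k_{1/2,0}(n)$.

If $\theta>0$, condition on the first $i$ and the last $K$ increments, and apply Theorem 3.7 to the steps in between. The test function is $\Psi$ multiplied by the indicator of a half-line, which expresses survival during the last $K$ steps. The theorem gives both the convergence and the bound, with $\kappa=\theta+2\varepsilon$. This proves the claim.

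By Step 1, for large $K$ the minimum $I_n$ is attained at time $0$ or at one of the times appearing in the claim, with probability close to $1$ for all large $n$. So the claim implies (i).

Finally, suppose $\theta\ge1$, so that $\varphi(1)<\infty$. Tilt $\mathbb P$ by $e^{X_n}/\varphi(1)^n$, and put $X_j^*=X_{n-j}-X_n$. Under the tilted law, $X^*$ is a random walk whose steps have Laplace transform $\varphi(1-s)/\varphi(1)$. Its minimizer is $1-\theta\le0$, and its minimum is $I_n^*=I_n-X_n$.

Thus $\mathbb Q_n$ is the corresponding weighted law for $X^*$, and $e_{n-j}=\exp(I_n^*-X_j^*)$. Claims (i) and (ii) follow from the cases already treated. Claim (iii) follows from the tightness of $I_n^*$. ∎

*Proof of Theorem 5.1.* Put $g(\lambda)=1-e^{-\lambda}$ in the Poisson case, and $g(\lambda)=\lambda/(1+\lambda)$ in the geometric case. The offspring generating function $f$ with mean $M$ satisfies $1-f(1-u)=g(Mu)$. Define
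$$\Phi(a,y)=\frac a{g(a/y)}=y+a\,\chi(a/y),\qquad \chi(\lambda)=\frac1{g(\lambda)}-\frac1\lambda .$$

With $\lambda=a/y$, the derivative $\partial_y\Phi=1-\lambda^2\chi'(\lambda)$ equals $(\lambda/2)^2/\sinh^2(\lambda/2)$ in the Poisson case and $1$ in the geometric case. So $\Phi$ is $1$-Lipschitz in $y$, and $\chi$ is nondecreasing with values in $[\frac12,1]$. In particular, $\Phi$ extends continuously to $[0,\infty)^2$.

Fix $s\in[0,1)$. Set $y_n=e_n/(1-s)$, and $y_j=\Phi(e_j,y_{j+1})$ for $j<n$. Composing generating functions shows, by backward induction, that $e_j/y_j=\mathbb E[1-s^{Z_n}\mid X,\,Z_j=1]$. Taking $j=0$,
$$\mathbb E[1-s^{Z_n}]=k(n)\,\mathbb Q_n[1/y_0]. \tag{5.2}$$
One of the $e_j$ equals $1$, so
$$\tfrac12\le y_0\le(1-s)^{-1}+\sum_je_j .$$

Let $y_0^K$ be the result of the same recursion with the indices $K<j<n-K$ skipped. It is a continuous function of the vector in Lemma 5.2(i). The properties of $\Phi$ give
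$$|y_0-y_0^K|\le\sum_{K<j<n-K}e_j .$$
By Lemma 5.2(i) and (ii), $y_0$ converges in law under $\mathbb Q_n$ to a finite random variable. Hence $\mathbb Q_n[1/y_0]$ has a limit $\Gamma(s)>0$. The choice $s=0$ proves the first assertion, and in general
$$\mathbb E[s^{Z_n}\mid Z_n>0]\to1-\Gamma(s)/\Gamma(0).$$

Changing $s$ to $0$ changes $y_0$ by at most $e_ns/(1-s)$. If $\theta\le0$, this tends to $0$ in probability. Then $\Gamma(s)=\Gamma(0)$ for all $s<1$, which means that the conditioned population tends to infinity.

If $\theta>0$, use the bound $1/y_0\le\min(2,(1-s)/e_n)$. By Lemma 5.2(iii), $\Gamma(s)\to0$ as $s\uparrow1$. The limiting generating function is therefore that of a probability distribution. ∎

**Remark 5.3.** The proof of Lemma 5.2, together with (4.3), identifies the order of $\mathbb Ee^{I_n}$. Up to a constant factor, $\mathbb P(Z_n>0)$ is asymptotic to
$$\begin{cases}\mathbb P(X_1,\dots,X_n\ge0),&\theta\le0,\\[2pt] \mathbb P(X_n\ge0)/n,&0<\theta<1,\\[2pt] \mathbb E\big[e^{X_n};\,X_1,\dots,X_n\le0\big],&\theta\ge1.\end{cases}$$
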